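\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\begin{document}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cl}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\spl}{\setminus \! \! \setminus}
\newcommand{\blank}{\vspace{0.5\baselineskip}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Guts}{\mathrm{Guts}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\artanh}{\mathrm{artanh}\,}

\title{THE MINIMAL LOSS OF VOLUME IN A NON-HYPERBOLIC DEHN FILLING}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every non-hyperbolic Dehn filling of an orientable hyperbolic
3-manifold decreases the Gromov norm by at least 2. We also show that
representations of a cusped manifold lose at least $2.02... = 2V_3$ of volume
as they diverge in the $\mathrm{SL}(2,\mathbb{C})$-character variety.
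Both constants are sharp. The proofs pass to the guts of an essential surface.
The main step is an additive counterpart of Miyamoto's inequality for manifolds
with totally geodesic boundary.
\end{abstract}

\section{Introduction}
\label{section:introduction}

The Gromov norm extends hyperbolic volume to every compact orientable 3-manifold
$N$ whose boundary is empty or consists of tori. Namely, $V_3 \|N\|$ is the total
volume of the hyperbolic pieces of $N$, where $V_3 = 1.01...$ is the volume of
a regular ideal tetrahedron \cite{Th78, So81}. Its behavior under Dehn filling
governs the set of volumes.

\begin{thm}
\label{thm:Thurston}
\emph{(Thurston \cite[Chapters 5 and 6]{Th78})}
If $N$ is a Dehn filling of a cusped hyperbolic 3-manifold $M$, then
$\|N\| \leq \|M\|$. There are hyperbolic fillings for which the difference is
arbitrarily small.
\end{thm}

The volume of a representation of $\pi_1(M)$ is likewise at most $\vol(M)$.
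It is natural to ask how much volume must be lost before the hyperbolic structure
degenerates. The following results are related to this question.

\begin{itemize}
\item For fillings along long slopes,

the loss was estimated by Neumann and Zagier \cite{NZ85}, Hodgson and Kerckhoff
\cite{HK05}, and Viaggi \cite{Vi26}. These fillings are hyperbolic.

\item For diverging representations,

Francaviglia and Savini \cite{FS17} showed that the loss is positive, which settled
the rank one case of a conjecture of Guilloux \cite{Gu16}. Their bound is not
explicit and may depend on $M$.

\item For degree one maps between closed hyperbolic manifolds,

Soma \cite{So01} showed that a map not homotopic to an isometry loses an amount
which depends on an upper bound for the volume.
\end{itemize}

We determine the optimal universal bounds for fillings and for representations.
In the following theorem any number of cusps may be filled.

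\begin{thm}
\label{thm:main}
Let $N$ be a non-hyperbolic Dehn filling of an orientable hyperbolic 3-manifold $M$.
Then
\[
\|N\| \leq \|M\| - 2 .
\]
Equality holds if and only if $M$ is the figure-eight knot complement or its sibling.
\end{thm}

Thus a filling which loses less than $2V_3$ of volume is hyperbolic.

\begin{thm}
\label{thm:ideal}
Let $M$ be an orientable hyperbolic 3-manifold of finite volume. Suppose that the
characters of representations $\rho_i \colon \pi_1(M) \to \mathrm{SL}(2,\mathbb{C})$
eventually leave every compact set. Then
\[
\limsup_{i \to \infty} |\vol(\rho_i)| \leq \max \{ 0, \ \vol(M) - 2.1 \} .
\]
If $M$ has a cusp, the left side is at most $\vol(M) - 2V_3$, with equality
if and only if $M$ is the figure-eight knot complement or its sibling.
\end{thm}

The same argument strengthens the degree inequality of Gromov and Thurston.

\begin{thm}
\label{thm:degree}
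Let $M$ be an orientable hyperbolic 3-manifold of finite volume. Let $N$ be a compact
connected orientable 3-manifold with empty or toral boundary which is not hyperbolic
and has $h$ hyperbolic pieces. If $f \colon (M, \partial M) \to (N, \partial N)$ has
non-zero degree, then
\[
\vol(M) \geq |\deg f| \, V_3 \|N\| + 2.1 \, h .
\]
The same inequality, with 1 in place of $|\deg f|$, holds if $N$ is a Dehn filling
of $M$.
\end{thm}

Agol \cite{Ag10} and Yoshida \cite{Yo13} found the minimal volumes for 2 and 4 cusps
by applying Miyamoto's inequality $\vol(L) \geq V_8 |\chi(L)|$ \cite{Mi94} to the guts
$L$ of an essential surface. Here $V_8 = 3.66...$ is the volume of a regular ideal
octahedron. We use guts in the same way, but we add a multiple of $|\chi(L)|$ to the
volume which survives the degeneration (Theorem \ref{thm:estimategeodbd}). Our
estimate does not count the cusps lying in Seifert pieces, and it does not settle
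Agol's conjecture \cite{Ag10} on the minimal volume for $n$ cusps.

The estimate is proved in Section \ref{section:estimate}, and the three theorems are
deduced in Section \ref{section:realization}. We use the barycenter method of Douady
and Earle \cite{DE86} and Besson, Courtois and Gallot \cite{BCG95}. Storm \cite{St07}
applied this method to manifolds with geodesic boundary, and it is also the tool of
\cite{FS17}. The additional volume here comes from applying it to atomic measures.
The packing argument follows Kojima and Miyamoto \cite{KM91, Mi94}, and the idea of
cutting a fundamental cycle down to the guts appears in Agol \cite{Ag99}.

\section{Review of guts and volumes of representations}
\label{section:review}

All 3-manifolds are smooth and oriented, and may have corners. Surfaces are two-sided
and triangulations are smooth. A hyperbolic manifold has finite volume, and we identify
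it with the compact manifold obtained by truncating its cusps. The universal cover of
$N$ is written $\widetilde{N}$, and $I = [0,1]$.

Let $S$ be a non-empty essential surface in a hyperbolic manifold $M$, that is,
an incompressible and $\partial$-incompressible surface with no spherical or
boundary-parallel component. We write $M \spl S$ for $M$ cut along $S$, and
$\partial_0$ for the part of its boundary coming from $S$.

\begin{thm}
\label{thm:JSJ}
\emph{(Jaco-Shalen, Johannson and Thurston; see \cite{Mo84} and \cite[Section 2]{Yo13})}
There are disjoint essential annuli with boundary in $\partial_0$ which cut $M \spl S$
into pieces $L$ of the following types.
\begin{enumerate}
\item $L = T^2 \times I$, where one boundary torus is a component of $\partial M$ and
the other meets $\partial_0$ in parallel incompressible annuli.
\item $L$ is a solid torus meeting $\partial_0$ in parallel incompressible annuli.
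\item $L$ is an $I$-bundle meeting $\partial_0$ in the $\partial I$-bundle.
\item $L$ has a hyperbolic structure with totally geodesic boundary $L \cap \partial_0$.
The rest of $\partial L$ consists of annular cusps and torus cusps.
\end{enumerate}
\end{thm}

The pieces of type 4 form $\Guts(S)$. Each of them has $\chi(L) \leq -1$, and its
geodesic boundary has area $4\pi |\chi(L)|$.

\begin{thm}
\label{thm:AST}
\emph{(Agol-Storm-Thurston \cite[Theorem 9.1]{AST07})}
For $M$ and $S$ as above, $\vol(M) \geq \vol(\Guts(S))$.
\end{thm}

\begin{thm}
\label{thm:CM}
\emph{(Cao-Meyerhoff \cite{CM01})}
An orientable cusped hyperbolic 3-manifold has volume at least $2V_3$. This volume is
attained exactly by the figure-eight knot complement and its sibling.
\end{thm}

For $z_0, \dots, z_3 \in \CP = \partial \mathbb{H}^3$, let $\Vol(z_0, \dots, z_3)$ be the
signed volume of the ideal tetrahedron which they span. This is an alternating
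M\"obius invariant cocycle. It vanishes if two points coincide. Otherwise it equals
$D(w)$, where $w$ is the cross ratio and $D$ is the Bloch-Wigner function. The function
$D$ is continuous on $\CP$ and vanishes at $0$, $1$ and $\infty$.

Let $N$ be a compact 3-manifold with empty or toral boundary. Suppose that $\pi_1(N)$
acts on a set $E$, and that $\omega \colon E^4 \to \mathbb{R}$ is an invariant
alternating cocycle. A \textit{labeling} is an equivariant function
$\lambda \colon \widetilde{N} \to E$ which is constant on each boundary component.
No continuity is required. Applying $\omega$ to the labels of the vertices of a
singular simplex gives a cocycle on $(N, \partial N)$. Let
$\langle \omega, \lambda \rangle$ be its value on the fundamental class. This number
is a sum over the tetrahedra of any triangulation. By the prism formula, it depends
only on the values of $\lambda$ on $\partial \widetilde{N}$.

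If $\pi_1(N)$ acts on $\CP$ through $\rho \colon \pi_1(N) \to \mathrm{SL}(2,\mathbb{C})$,
then a labeling exists, because commuting matrices have a common eigenvector.
The \textit{volume of $\rho$} is $\vol(\rho) = \langle \Vol, \lambda \rangle$. It does
not depend on $\lambda$, and it equals $\vol(N)$ for the holonomy of a hyperbolic
manifold $N$ \cite{Du99, Fr04}.

\section{Decorated representations of 3-manifolds with boundary}
\label{section:decorated}

In this section we define a volume for representations of the pieces in Theorem
\ref{thm:JSJ}, and we express it as an integral.

Let $L$ be such a piece. The \textit{faces} of $L$ are the components of
$L \cap \partial_0$ and the tori of $\partial M$ contained in $L$. The rest of
$\partial L$ consists of annuli. The components of their preimages in $\widetilde{L}$
are called \textit{lifted faces} and \textit{lifted annuli}.

\begin{dfn}
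A \textit{decorated representation} of $L$ is a pair $(\rho, \zeta)$, where
$\rho \colon \pi_1(L) \to \mathrm{PSL}(2,\mathbb{C})$ is a homomorphism and $\zeta$ is an
equivariant map from the set of lifted faces to $\CP$.

Triangulate $L$ so that the faces are subcomplexes. Label the vertices of
$\widetilde{L}$ equivariantly by points of $\CP$ so that
\begin{itemize}
\item a vertex in a lifted face $F$ has label $\zeta(F)$, and
\item a vertex in a lifted annulus between $F$ and $F'$ has label $\zeta(F)$ or
$\zeta(F')$.
\end{itemize}
We define $\vol(\rho, \zeta)$ to be the sum, over the tetrahedra of $L$, of $\Vol$
applied to the labels of a lift.
\end{dfn}

The independence of these choices will follow from Lemma \ref{lem:integral}.

\begin{dfn}
A \textit{field} on a manifold $W$ is a family of probability measures
\[
\mu(w) = \sum_v \mu_v(w) \, \delta_{z_v} \qquad (w \in W)
\]
on $\CP$ with the following properties. The $z_v$ are countably many fixed points,
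not necessarily distinct. The weights $\mu_v \geq 0$ define a smooth map
$W \to \ell^1$. Finally, the quadratic form
\[
G_\mu = \sum_{\mu_v > 0} \frac{d\mu_v \otimes d\mu_v}{\mu_v}
\]
is locally bounded.
\end{dfn}

If $\mu$ and $\nu$ are fields and $\theta$ is a smooth function, then
$\cos^2 \theta \, \mu + \sin^2 \theta \, \nu$ is a field, indexed by the disjoint union
of the index sets. Indeed, since $\sum d\mu_v = \sum d\nu_v = 0$, its quadratic form is
at most
\begin{equation}
\label{eq:mix}
G_\mu + G_\nu + 4 \, d\theta^2 .
\end{equation}

For $y \in \mathbb{H}^3$, let $\eta_v(y)$ be the unit vector at $y$ pointing to $z_v$.
Let $W^\circ \subset W$ be the open set on which every point of $\CP$ has mass less
than $1/2$. For $w \in W^\circ$, the equation
\begin{equation}
\label{eq:bary}
\sum_v \mu_v(w) \, \eta_v(y) = 0
\end{equation}
has a unique solution $y = \mathrm{bar}(w)$, the \textit{barycenter}
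\cite{DE86}, \cite[Appendix A]{BCG95}. We define a 3-form $\beta_\mu$ on $W$ as the
pullback of the volume form of $\mathbb{H}^3$ by $\mathrm{bar}$ on $W^\circ$, and as
zero elsewhere.

\begin{lem}
\label{lem:jacobian}
The map $\mathrm{bar}$ is smooth. If $W$ is a Riemannian 3-manifold, then at every
interior point
\[
|\beta_\mu| \leq \frac{\sqrt{27}}{8} \sqrt{\det G_\mu} .
\]
If some weight at this point is $p \geq 1/4$, then
$|\beta_\mu| \leq 2 \sqrt{p(1-p)^3} \sqrt{\det G_\mu}$.
\end{lem}

\noindent
\textit{Proof.}
We work on $W^\circ$. Put $H = \sum \mu_v \, \eta_v \otimes \eta_v$, and let
$\kappa_1 \geq \kappa_2 \geq \kappa_3$ be its eigenvalues. Their sum is 1, and
$\kappa_1 < 1$ because the measure is not supported on two points. The covariant
derivative of $\eta_v$ is $\eta_v \otimes \eta_v - \mathrm{Id}$. Hence the implicit
function theorem applies to (\ref{eq:bary}) and gives
\[
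(\mathrm{Id} - H) \, d\mathrm{bar} = \sum_v \eta_v \otimes d\mu_v .
\]
At an interior point, $\mu_v = 0$ implies $d\mu_v = 0$. By the Cauchy-Binet formula and
the Cauchy-Schwarz inequality, the determinant of the right side is at most
$\sqrt{\det H \det G_\mu}$ in absolute value. We have
\[
\frac{\sqrt{\det H}}{\det (\mathrm{Id} - H)}
= \frac{\sqrt{\kappa_1}}{1 - \kappa_1} \cdot
\frac{\sqrt{\kappa_2 \kappa_3}}{\kappa_1 + \kappa_2 \kappa_3}
\leq \frac{2 \sqrt{\kappa_1}}{(1 + \kappa_1)^2},
\]
since $\sqrt{x}/(\kappa_1 + x)$ increases for $x \leq \kappa_1$ and
$\kappa_2 \kappa_3 \leq (1 - \kappa_1)^2/4 \leq \kappa_1$. The last expression decreases
for $\kappa_1 \geq 1/3$, and its value at $1/3$ is $\sqrt{27}/8$.

Suppose that $\mu_u = p \geq 1/4$. By (\ref{eq:bary}),
$\sum_{v \neq u} \mu_v \langle \eta_v, \eta_u \rangle = -p$. Therefore
\[
\kappa_1 \geq \langle H \eta_u, \eta_u \rangle \geq p + \frac{p^2}{1-p}
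= \frac{p}{1-p} \geq \frac{1}{3} .
\]
Substituting $p/(1-p)$ for $\kappa_1$ gives the second bound.
\hfill $\square$

\blank

In particular $\beta_\mu$ is locally bounded. It satisfies Stokes' theorem although it
is not continuous.

\begin{lem}
\label{lem:stokes}
If $\mu$ is a field on a compact oriented 4-manifold $W$ with corners, then
$\int_{\partial W} \beta_\mu = 0$.
\end{lem}

\noindent
\textit{Proof.}
Almost every $y \in \mathbb{H}^3$ is a regular value of $\mathrm{bar}$ on each stratum
of $W^\circ$, and lies on no geodesic joining two of the points $z_v$. Fix such a $y$.
If (\ref{eq:bary}) holds and some point has mass at least $1/2$, then the measure is
supported on the ends of a geodesic through $y$, which we have excluded. Thus
$\mathrm{bar}^{-1}(y)$ is the set of all solutions $w \in W$ of (\ref{eq:bary}).
It is therefore a compact oriented 1-manifold, and the signed number of its points in
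$\partial W$ is zero. By the area formula, $\int_{\partial W} \beta_\mu$ is the integral
of this number over $y$.
\hfill $\square$

\blank

A field on $\widetilde{L}$ is \textit{admissible} for $(\rho, \zeta)$ if it is
$\rho$-equivariant, gives mass at least $1/2$ to $\zeta(F)$ on each lifted face $F$, and
is supported on $\{ \zeta(F), \zeta(F') \}$ on each lifted annulus between $F$ and $F'$.
Admissible fields are constructed in the proofs of Lemmas \ref{lem:vanish} and
\ref{lem:cusp}.

\begin{lem}
\label{lem:integral}
If $\mu$ is admissible, then $\vol(\rho, \zeta) = \int_L \beta_\mu$.
\end{lem}

\noindent
\textit{Proof.}
On a tetrahedron $\sigma$ of $\widetilde{L}$ with labels $z_0, \dots, z_3$ and
barycentric coordinates $u_0, \dots, u_3$, consider the field
$\nu = \sum u_j^2 \delta_{z_j} / \sum u_j^2$. These fields agree on common faces.

We claim that $\int_\sigma \beta_\nu = \Vol(z_0, \dots, z_3)$. If the labels lie on a
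circle, all the barycenters lie in a plane and both sides vanish. Otherwise
(\ref{eq:bary}) has a solution with positive weights exactly when $y$ is interior to
the ideal tetrahedron, and then the weights are unique. Hence $\mathrm{bar}$ maps the
interior of $\sigma$ bijectively to the interior of the ideal tetrahedron. The sign is
correct for a regular tetrahedron, since increasing the $j$-th weight moves the
barycenter toward $z_j$. It is correct in general by continuity.

Now apply Lemma \ref{lem:stokes} to $\cos^2 \theta \, \mu + \sin^2 \theta \, \nu$ on each
$\sigma \times [0, \pi/2]$, and sum over the tetrahedra of $L$. The terms from interior
triangles cancel by equivariance. Over $\partial \widetilde{L}$ some point always has
mass at least $1/2$, so the terms from boundary triangles vanish. We obtain
$\int_L \beta_\mu = \int_L \beta_\nu = \vol(\rho, \zeta)$.
\hfill $\square$

\begin{lem}
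\label{lem:vanish}
If $L$ is of type 1, 2 or 3, then $\vol(\rho, \zeta) = 0$.
\end{lem}

\noindent
\textit{Proof.}
In type 3, $\widetilde{L}$ is the product of a surface and $I$, and it has two lifted
faces. Put $B = I$. In types 1 and 2, $\widetilde{L} = B \times \mathbb{R}$, where $B$
is a strip or a disk and each lifted face is a union of lines
$\{ b \} \times \mathbb{R}$. The group $\pi_1(L)$ acts on $B$ through a cyclic group,
generated by a translation of the strip, a finite order rotation of the disk, or a
symmetry of the interval.

Choose an equivariant locally finite family of smooth functions $\psi_F$ on $B$,
indexed by the lifted faces, with $\sum \psi_F^2 = 1$. We can arrange that on
$\partial \widetilde{L}$ the function $\psi_F$ vanishes outside $F$ and the interiors of
the adjacent lifted annuli. Then $\mu = \sum \psi_F^2 \delta_{\zeta(F)}$ is admissible.
It factors through $B$, and $\dim B \leq 2$. Hence $\beta_\mu = 0$.
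\hfill $\square$

\section{Estimate of volume}
\label{section:estimate}

We now treat the pieces of type 4.

\begin{thm}
\label{thm:estimategeodbd}
Let $L$ be an orientable hyperbolic 3-manifold of finite volume with non-empty totally
geodesic boundary. Every decorated representation of $L$ satisfies
\[
\vol(L) \geq |\vol(\rho, \zeta)| + 2.1 \, |\chi(L)| .
\]
\end{thm}

Here the faces are the geodesic boundary components and the torus cusps. The constant
cannot be made larger than $V_8 - V_3 = 2.64...$. Indeed, drilling the two edges of the
regular ideal triangulation of the figure-eight knot complement gives a manifold $L$
with $\vol(L) = 2V_8$ and $\chi(L) = -2$. The holonomy of the knot complement gives a
decorated representation of $L$ of volume $2V_3$.

We regard $\widetilde{L}$, with its cusps, as the complement in $\mathbb{H}^3$ of
disjoint open half-spaces. Let $\Pi_v$ be their boundary planes and $\Delta_v$ their
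disks at infinity. These disks have full measure in the sphere, since the limit set of
a geometrically finite group of the second kind has measure zero \cite{Ah66}.
Let $d_v$ be the distance to $\Pi_v$. Seen from a point of $\widetilde{L}$, the disk
$\Delta_v$ is a cap of angular radius $\arccos(\tanh d_v)$, and its normalized visual
measure is
\[
p_v = \frac{1 - \tanh d_v}{2} .
\]
We put
\[
\mu = \sum_v p_v \, \delta_{\zeta(\Pi_v)}, \qquad J = |\beta_\mu| .
\]
The weights are smooth in $\ell^1$ because the Poisson kernel is smooth. The proof of
the next lemma shows that $G_\mu$ is bounded, so $\mu$ is an equivariant field.
For $s, t \in [0,1]$, put
\[
\varphi(s) = 3s - s^3, \qquad
j(s,t) = \frac{(1+s)\sqrt{1-s^2}}{\sqrt{27}} \, \bigl( \varphi(s) + \varphi(t) \bigr) .
\]

\begin{lem}
\label{lem:pointwise}
We have $J \leq 1$. At a point at distance $d$ from a boundary plane, with
$s = \tanh d \leq 1/2$, we have $J \leq j(s,1)$. If moreover another boundary plane is
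at distance $d'$, with $d + d' \leq \log 3$, then $J \leq j(s, \tanh d')$.
\end{lem}

\noindent
\textit{Proof.}
Let $n_v$ be the unit vector pointing to $\Pi_v$. The gradient of $p_v$ is
$2p_v(1-p_v) n_v$, so $G_\mu = 4 \sum p_v (1-p_v)^2 \, n_v \otimes n_v$. Integration over
the cap $\Delta_v$ in the unit tangent sphere gives
\[
3 \int_{\Delta_v} \xi \otimes \xi \, d\xi = 3 p_v (1-p_v)^2 \, n_v \otimes n_v + K_v,
\]
where
\[
K_v = (3p_v^2 - 2p_v^3) \, \mathrm{Id} - q_v \, n_v \otimes n_v, \qquad
q_v = 3p_v^2 (1 - p_v) .
\]
The smallest eigenvalue of $K_v$ is $p_v^3 \geq 0$. The left sides sum to $\mathrm{Id}$,
and hence
\[
\frac{3}{4} G_\mu = \mathrm{Id} - \sum_v K_v \leq \mathrm{Id} .
\]
Lemma \ref{lem:jacobian} gives $J \leq 1$. Applying its second bound with
$p = (1-s)/2 \geq 1/4$, we obtain
\begin{equation}
\label{eq:J}
J \leq \frac{4}{\sqrt{27}} (1+s) \sqrt{1-s^2} \,
\sqrt{\det \Bigl( \frac{3}{4} G_\mu \Bigr)} .
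\end{equation}

Write $p, q, n, K$ for the data of the first plane. Since
$3p^2 - 2p^3 = (2 - \varphi(s))/4$,
\[
\det (\mathrm{Id} - K) = (1 - p^3) \Bigl( \frac{\varphi(s) + 2}{4} \Bigr)^2 .
\]
Together with (\ref{eq:J}), this proves $J \leq j(s,1)$.

Write $p', q', n', K'$ for the data of the second plane. Put $t = \tanh d'$ and
$A = (\varphi(s) + \varphi(t))/4$, and let $\alpha$ be the angle between $n$ and $n'$.
Then $\mathrm{Id} - K - K' = A \, \mathrm{Id} + q \, n \otimes n + q' \, n' \otimes n'$
and $A + q + q' = 1 - p^3 - p'^3$. Therefore
\begin{equation}
\label{eq:det}
\det (\mathrm{Id} - K - K')
= A \bigl( A (1 - p^3 - p'^3) + q q' \sin^2 \alpha \bigr) .
\end{equation}
By (\ref{eq:J}), it is enough to show that this is at most $A^2$.

The assumption $d + d' \leq \log 3$ says that $s + t \leq \frac{4}{5}(1 + st)$. It implies
$t \leq 4/5$, so $s^2 + t^2 < 1$. Since the two caps are disjoint,
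$\alpha \geq \arccos s + \arccos t \geq \pi/2$. Hence
\[
\sin^2 \alpha \leq \bigl( s \sqrt{1-t^2} + t \sqrt{1-s^2} \bigr)^2
\leq (s+t)^2 (1 - st) \leq \frac{4}{5} (s+t) .
\]
On the other hand, $A = (s+t)(3 - s^2 + st - t^2)/4 \geq 0.59 \, (s+t)$. Thus
$\sin^2 \alpha \leq \frac{3}{2} A$. The inequality $\sqrt{p} \, (1-p) \leq 2/\sqrt{27}$
gives
\[
q q' \leq \frac{4}{3} (p p')^{3/2} \leq \frac{2}{3} (p^3 + p'^3) .
\]
Therefore $q q' \sin^2 \alpha \leq A (p^3 + p'^3)$, and (\ref{eq:det}) is at most $A^2$.
\hfill $\square$

\begin{lem}
\label{lem:cusp}
$|\vol(\rho, \zeta)| \leq \int_L J$.
\end{lem}

\noindent
\textit{Proof.}
On $\Pi_v$ we have $p_v = 1/2$. To obtain an admissible field, we only have to modify
$\mu$ in the cusps. Describe a cusp in upper half-space coordinates $(x_1, x_2, x_3)$,
with the parabolic point at infinity. For a torus cusp $F$, put
$\nu = \delta_{\zeta(F)}$. For an annular cusp between the faces $F = \{ x_1 = 0 \}$ and
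$F' = \{ x_1 = 1 \}$, put
\[
\nu = \cos^2 \frac{\pi x_1}{2} \, \delta_{\zeta(F)}
+ \sin^2 \frac{\pi x_1}{2} \, \delta_{\zeta(F')} .
\]
Fix a smooth function $\theta_0$ equal to $0$ on $(-\infty, 0]$ and to $\pi/2$ on
$[1, \infty)$. For large $R$, replace $\mu$ in the cusp by
$\cos^2 \theta \, \mu + \sin^2 \theta \, \nu$, where $\theta = \theta_0 (\log x_3 - R)$.
The resulting field is admissible on $L$ truncated at $\log x_3 = R + 1$.

The zone $R \leq \log x_3 \leq R + 1$ has volume $O(e^{-2R})$. By (\ref{eq:mix}), the
quadratic form of the new field is bounded there by $\pi^2 dx_1^2$ plus a constant
multiple of the hyperbolic metric. The square root of its determinant is thus $O(e^R)$.
By Lemma \ref{lem:jacobian}, the zone contributes $O(e^{-R})$ to the integral in
Lemma \ref{lem:integral}. Let $R \to \infty$.
\hfill $\square$

\blank

\noindent
\textit{Proof of Theorem \ref{thm:estimategeodbd}.}
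Since $4\pi \cdot 0.1676 > 2.1$, it is enough by Lemma \ref{lem:cusp} to show that
$\int_L (1 - J)$ is at least $0.1676$ times the area of the geodesic boundary.
As $1 - J \geq 0$, we may integrate over a collar.

Let $\Pi$ and $\Pi'$ be boundary planes at distance $\ell \geq 0$, and put
$k = \tanh (\ell/2)$. Move a distance $d$ from $x \in \Pi$ along the inward normal.
A computation in the hyperboloid model shows that the signed distance $d'$ to $\Pi'$
satisfies
\begin{equation}
\label{eq:distance}
\sinh d' = \sinh d + \frac{2 \cosh d}{1 - k^2} \, \bigl( \tau_{\Pi'}(x) - \tanh d \bigr),
\qquad
\tau_{\Pi'}(x) = \frac{\sinh \mathrm{dist}(x, \Pi')}{1 + \cosh \ell} .
\end{equation}
If $\ell > 0$, then $\tau_{\Pi'} = k \cosh r$, where $r$ is the distance from the foot of
the common perpendicular. If $\ell = 0$, then $\tau_{\Pi'}$ is the exponential of a
Busemann function. Hence $U_{\Pi'} = \{ \tau_{\Pi'} < 1/2 \} \subset \Pi$ is empty, a disk
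or a horodisk.

\begin{cl}
\label{cl:disjoint}
The sets $U_{\Pi'} \subset \Pi$ are pairwise disjoint.
\end{cl}

Indeed, suppose that $x$ lies in two of them, and go to the point over $x$ with
$\tanh d = 1/2$. By (\ref{eq:distance}), we see from there three disjoint caps, one of
radius $\pi/3$ and two of larger radius. The mutual distances of their centers sum to
more than $2\pi$. This is impossible on the unit sphere, and the claim follows.

Put $\tau = \tau_{\Pi'}$ on $U_{\Pi'}$, and $\tau = 1/2$ outside these sets. If
$0 \leq \tanh d < \tau(x)$, then (\ref{eq:distance}) shows that every other plane is at
signed distance greater than $d$. Thus the points with $\tanh d < \tau(x)$ form an
embedded collar in $L$. Its volume element is $(1 - s^2)^{-2} \, ds$ times the area
element, where $s = \tanh d$.

A disk $U_{\Pi'}$ embeds in the boundary of $L$, and a horodisk covers a neighborhood of
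a puncture. On either image, $\tau$ is uniformly distributed on $[k, 1/2]$ with respect
to area. Let $m$ be the integral of $1 - J$ over the part of the collar above this image,
divided by the area of the image. We show that $m > 0.1676$ in three cases.

\blank

(i) Suppose that $k \geq 1/4$. From $\sqrt{1 - s^2} \leq 1 - s^2/2$ we obtain
\[
\sqrt{27} \, j(s,1) \leq 2 + 5s + 2s^2 - \frac{7}{2} s^3 \leq 2 + \frac{37}{7} s .
\]
Hence $1 - j(s,1) \geq 0.615 - 1.02 s > 0$ for $0 \leq s \leq 1/2$. By
Lemma \ref{lem:pointwise}, the contribution per unit area at $x$ is at least
\[
\int_0^\tau (0.615 - 1.02 s)(1 + 2s^2) \, ds
= 0.615 \tau - 0.51 \tau^2 + 0.41 \tau^3 - 0.51 \tau^4 .
\]
This function increases on $[0, 1/2]$, and its mean on $[1/4, 1/2]$ is $0.1679...$.
Therefore $m > 0.1676$. The same bound holds over the complement of the sets $U_{\Pi'}$,
where $\tau = 1/2$.

\blank

For the other cases we use the coordinates $a = \sinh d$ and $b = \sinh d'$, and we
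write $j$ for $j(\tanh d, \tanh d')$. By (\ref{eq:distance}), $\tau$ equals
\[
\tau_k(a,b) = \frac{2a + (1 - k^2)(b - a)}{2 \sqrt{1 + a^2}} .
\]
The triangle inequality gives $d + d' \leq 2 \, \artanh \tau < \log 3$, so $J \leq j$ by
Lemma \ref{lem:pointwise}. Changing variables from $(s, \tau)$ to $(a,b)$, we obtain
\begin{equation}
\label{eq:mean}
m \geq \frac{1 - k^2}{1 - 2k} \iint_{R_k} (1 - j) \, da \, db, \qquad
R_k = \Bigl\{ 0 \leq a \leq b, \ k \leq \tau_k < \frac{1}{2} \Bigr\} .
\end{equation}
We have $0 \leq 1 - j \leq 1$ on these regions, because $j(s,t) \leq j(s,1) < 1$.

\blank

(ii) Suppose that $k = 0$. Put $c = \sqrt{1 + a^2}$. The region $R_0$ is given by
$0 \leq a < 1/\sqrt{3}$ and $a \leq b < c - a$, and its area is $\frac{1}{4} \log 3$.
A primitive of $\varphi(\tanh d')$ with respect to $b$ is
$\Phi(b) = 2\sqrt{1 + b^2} - 1/\sqrt{1 + b^2}$. Hence
$\sqrt{27} \iint_{R_0} j \, da \, db = I_1 + I_2$, where
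\begin{align*}
I_1 &= \int_0^{1/\sqrt{3}} \frac{1+s}{c} \, \Phi(c - a) \, da, \\
I_2 &= \int_0^{1/\sqrt{3}} \frac{1+s}{c}
\bigl( \varphi(s)(c - 2a) - \Phi(a) \bigr) \, da .
\end{align*}
The substitutions $r = \sqrt{1 + (c-a)^2}$ and $s = \sin \vartheta$ give
\begin{align*}
I_1 &= \int_{2/\sqrt{3}}^{\sqrt{2}} \Bigl( \frac{2}{r^2} + \frac{2}{r^2 - 1} \Bigr) dr
= \sqrt{3} - \sqrt{2} + 2 \log \frac{2 + \sqrt{3}}{1 + \sqrt{2}} = 1.18900..., \\
I_2 &= \int_0^{\pi/6} \Bigl( 3 + 6s - s^2 - 2s^3 - \frac{4}{1-s} \Bigr) d\vartheta
= \frac{5\pi}{12} + \frac{26}{3} - \frac{49 \sqrt{3}}{8} = -0.63314... .
\end{align*}
Therefore
\[
m \geq m_0 := \frac{\log 3}{4} - \frac{I_1 + I_2}{\sqrt{27}} = 0.16767... .
\]

(iii) Suppose that $0 < k < 1/4$. Since $\tau_k \leq \tau_0$, the region $R_0$ is
contained in the union of $R_k$ and $\{ 0 \leq a \leq b, \ \tau_k < k \}$. The latter set
has area
\[
\frac{2}{1 - k^2} \int_0^k \frac{k - s}{(1 - s^2)^2} \, ds = \frac{k \, \artanh k}{1 - k^2} .
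\]
Thus (\ref{eq:mean}) gives
\[
m \geq \frac{(1 - k^2) m_0 - k \, \artanh k}{1 - 2k}
= m_0 + \frac{k \bigl( (2 - k) m_0 - \artanh k \bigr)}{1 - 2k} .
\]
We have $(2 - k) m_0 > 0.29$ and $\artanh k < 0.26$. Hence $m \geq m_0$.
\hfill $\square$

\blank

We next transfer this estimate to a manifold without geodesic boundary. The following
notion covers all the degenerations in Section \ref{section:introduction}.

\begin{dfn}
A \textit{tree of spheres} for a group $\Gamma$ consists of
\begin{itemize}
\item a simplicial tree $T$ on which $\Gamma$ acts without inversions,
\item a Riemann sphere $C_x$ for each vertex $x$, with an action of $\Gamma$ by
biholomorphic maps $C_x \to C_{\gamma x}$, and
\item an equivariant choice of a point $\pi_x(e) \in C_x$ for each edge $e$ at $x$.
\end{itemize}
\end{dfn}

Let $E$ be the disjoint union of the set of edges, the set of ends, and all the spheres
$C_x$. We regard a point of $C_y$ as lying at $y$. Extend $\pi_x$ to a map $E \to C_x$ as
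follows. It is the identity on $C_x$. For any other $z \in E$, put $\pi_x(z) = \pi_x(e)$,
where $e$ is the edge at $x$ leading toward $z$. For an invariant set $X$ of vertices,
put
\[
\omega_X (z_0, \dots, z_3) = \sum_{x \in X} \Vol \bigl( \pi_x(z_0), \dots, \pi_x(z_3) \bigr) .
\]
At most one term is non-zero, since $z_0, z_1, z_2$ can have distinct images only at
their median. Thus $\omega_X$ is an invariant alternating cocycle on $E$.

\begin{thm}
\label{thm:mainestimate}
Let $M$ be an orientable hyperbolic 3-manifold. Take a tree of spheres for $\pi_1(M)$ with
no fixed vertex, and a labeling $\lambda \colon \widetilde{M} \to E$. Let
$X_1, \dots, X_h$ be disjoint invariant sets of vertices with
$\langle \omega_{X_i}, \lambda \rangle \neq 0$ for every $i$. Then
\[
\vol(M) \geq \sum_{i=1}^h |\langle \omega_{X_i}, \lambda \rangle| + 2.1 \, h .
\]
\end{thm}

\noindent
\textit{Proof.}
We first construct an equivariant map $g \colon \widetilde{M} \to T$. Let $P$ be a boundary
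plane of $\widetilde{M}$ and $z_P$ its label. If the stabilizer of $P$ fixes a vertex, we
map $P$ to such a vertex and call $P$ \textit{elliptic}. Otherwise this group
$\mathbb{Z}^2$ translates a line of $T$, and $z_P$ is an end of the line. Then we map $P$
onto the line by an equivariant affine function.

Extend $g$ transversely to the midpoints of the edges. Their preimage descends to a
surface $S \subset M$. By the standard modifications of $g$ \cite[Section 2.3]{CS83}, we
may assume that $S$ is incompressible and has no spheres or boundary-parallel tori.
These modifications keep $g$ constant on each elliptic plane and unchanged on the other
planes. A non-elliptic plane contains at most one line mapped to a given midpoint, so no
component of $S$ is a boundary-parallel annulus. As $M$ is irreducible with toral
boundary, $S$ is essential. It is non-empty because no vertex is fixed.

Decompose $M \spl S$ by Theorem \ref{thm:JSJ}. Each lifted piece is mapped by $g$ into
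the half-edges around a vertex $x$, and we say that it lies over $x$. Take a triangulation
of $M$ in which $S$ and the annuli are subcomplexes and no lifted tetrahedron meets two
boundary planes. Label the vertices of $\widetilde{M}$ equivariantly as follows.
\begin{itemize}
\item On a lift of a component of $S$, use the edge to whose midpoint it is mapped.
\item On an elliptic plane $P$, use $z_P$.
\item In the interior of a lifted annulus of a piece, use the label of one of its sides.
\item In the interior of a piece over $x$, use any points of $C_x$.
\end{itemize}

These labels are not constant on a non-elliptic plane $P$. Attach a collar to $P$, with
no interior vertices and with the label $z_P$ on its outer side. The labels in the collar
are edges and an end of one line. Every $\pi_x$ takes at most two values on them, so the
collar contributes nothing. Hence $\langle \omega_X, \lambda \rangle$ is the sum of
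$\omega_X$ over the tetrahedra of $M$ with the above labels.

Consider a tetrahedron in a piece over $x$. Each of its labels is an edge at $x$ or a
point of $C_x$, except possibly for a single value $z_P$. If $y \neq x$, then $\pi_y$
takes at most two values on these labels. Thus only the term of $x$ contributes to
$\omega_X$. For a piece $L$ with a lift over $x$, the action of $\pi_1(L)$ on $C_x$ and
the images of the labels under $\pi_x$ define a decorated representation
$(\rho_L, \zeta_L)$. By Lemma \ref{lem:vanish},
\[
\langle \omega_X, \lambda \rangle = \sum_L \vol(\rho_L, \zeta_L),
\]
where $L$ runs over the components of $\Guts(S)$ whose lifts lie over $X$.

In particular, each $X_i$ has at least one such component, so
$|\chi(\Guts(S))| \geq h$. Theorems \ref{thm:AST} and \ref{thm:estimategeodbd} give
\[
\vol(M) \geq \vol(\Guts(S)) \geq
\sum_{i=1}^h |\langle \omega_{X_i}, \lambda \rangle| + 2.1 \, |\chi(\Guts(S))| ,
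\]
which proves the theorem.
\hfill $\square$

\section{Realization of trees of spheres}
\label{section:realization}

It remains to construct a tree of spheres in each of the situations of
Section \ref{section:introduction}.

\blank

\noindent
\textit{Proof of Theorem \ref{thm:degree}.}
We may assume that $h \geq 1$. Cut $N$ along the spheres and tori of its prime and JSJ
decompositions, and cap off the spheres with balls. Let $Q_1, \dots, Q_h$ be the
hyperbolic pieces. Let $T$ be the tree dual to the lifts of the spheres and tori in
$\widetilde{N}$, and let $X_i$ be the set of vertices corresponding to $Q_i$.

For $x \in X_i$, let $C_x$ be the sphere at infinity of $\widetilde{Q_i}$. A torus edge at
$x$ is sent to the corresponding parabolic point. A sphere edge has trivial stabilizer,
and we choose its point arbitrarily, subject to equivariance. At any other vertex, we let
the stabilizer act trivially on $C_x$ and send all the edges to one point. This is a tree
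of spheres for $\pi_1(N)$. Each boundary torus of $N$ lies in a piece, so its group fixes
a point of some $C_x$. These points give a labeling $\lambda$ of $N$.

To compute $\langle \omega_{X_i}, \lambda \rangle$, label the lifted spheres and tori by
their edges, and the interior of the piece over $x$ by points of $C_x$. As in the proof
of Theorem \ref{thm:mainestimate}, only the tetrahedra in $Q_i$ contribute. Extending the
labels constantly over the capping balls, we obtain a labeling for the holonomy of $Q_i$.
Therefore
\[
\langle \omega_{X_i}, \lambda \rangle = \vol(Q_i) .
\]

Since $N$ is not hyperbolic and $h \geq 1$, the system of spheres and tori is non-empty.
They are essential, and by the Poincar\'e conjecture no prime summand is simply connected.
Hence the splitting of $\pi_1(N)$ is non-trivial. No subgroup of finite index fixes a
vertex, because a group acting without inversions and with a finite orbit fixes a vertex.

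Suppose that $f \colon (M, \partial M) \to (N, \partial N)$ has non-zero degree. The image of
$\pi_1(M)$ has finite index, so it fixes no vertex. The pullback of $\lambda$ is a labeling
of $M$, and its pairing with $\omega_{X_i}$ is $\deg f \cdot \vol(Q_i)$. The assertion
follows from Theorem \ref{thm:mainestimate}.

Suppose that $N$ is a Dehn filling of $M$. Then $\pi_1(M) \to \pi_1(N)$ is onto. A cyclic
subgroup of $\pi_1(N)$ fixes an end of $T$ or a point of some $C_x$. Hence we may take
$\lambda$ to be constant on each lift of a filling solid torus. These solid tori contribute
nothing, and $\lambda$ induces a labeling of $M$ whose pairing with $\omega_{X_i}$ is
$\vol(Q_i)$. We apply Theorem \ref{thm:mainestimate} again.
\hfill $\square$

\blank

\noindent
\textit{Proof of Theorem \ref{thm:main}.}
If $N$ has a hyperbolic piece, Theorem \ref{thm:degree} gives
$V_3 (\|M\| - \|N\|) \geq 2.1 > 2V_3$. This case cannot occur when $\vol(M) = 2V_3$.
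If $N$ has no hyperbolic piece, then $\|N\| = 0$, and both the inequality and the case of
equality follow from Theorem \ref{thm:CM}.
\hfill $\square$

\blank

\noindent
\textit{Proof of Theorem \ref{thm:ideal}.}
Passing to a subsequence, we may assume that $|\vol(\rho_i)|$ converges to the upper limit
and that $|\mathrm{tr} \, \rho_i(\gamma)| \to \infty$ for some $\gamma \in \pi_1(M)$.
Fix a triangulation of $M$. Consider the pairs $(\rho, \lambda)$, where $\rho$ is a
representation and $\lambda$ is the restriction to the vertices of a labeling by $\CP$.
They form a complex algebraic set. Choose a pair $(\rho_i, \lambda_i)$ for each $i$.

We may assume that the tetrahedra with four distinct labels are the same ones
$\sigma_1, \dots, \sigma_n$ for all $i$. Let $Z$ be the locally closed set of pairs for
which exactly these tetrahedra have four distinct labels. Their cross ratios and the trace
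of $\gamma$ define a morphism $\Psi \colon Z \to (\CP)^{n+1}$. After passing to a further
subsequence, $\Psi(\rho_i, \lambda_i)$ converges to a point
$w = (w_1, \dots, w_n, \infty)$. By the continuity of $D$,
\[
\lim_{i \to \infty} \vol(\rho_i) = D(w_1) + \dots + D(w_n) .
\]

A projective closure of the graph of $\Psi$ contains a point over $w$. Take an irreducible
curve through this point which meets the graph, and expand in a local parameter $u$ of its
normalization. We obtain a point $(\rho, \lambda)$ of $Z$ over the field
$\mathbb{K} = \mathbb{C}((u))$ such that $\Psi(\rho, \lambda)$ reduces to $w$ at $u = 0$.

Let $T$ be the Bruhat-Tits tree of $\mathrm{SL}(2, \mathbb{K})$ \cite[Chapter II]{Se80}, as in
Culler and Shalen \cite{CS83}. A vertex $x$ is the homothety class of a lattice
$\Lambda \subset \mathbb{K}^2$. The edges at $x$ correspond to the points of the Riemann
sphere $C_x = \mathbb{P}(\Lambda / u\Lambda)$, and the set of ends is
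$\mathbb{P}^1(\mathbb{K})$. Thus $\rho$ defines a tree of spheres, and $\lambda$ defines a
labeling by ends. No vertex is fixed, because $\mathrm{tr} \, \rho(\gamma)$ has a pole.

Let $X$ be the set of all vertices. The median of the ends $\infty, 0, 1$ is the class of
$\mathbb{C}[[u]]^2$, where $\pi_x$ is reduction modulo $u$. Since $\omega_X$ is invariant
under $\mathrm{PGL}(2, \mathbb{K})$, its value on four distinct ends is $D$ of the reduction
of their cross ratio. Hence
\[
\langle \omega_X, \lambda \rangle = D(w_1) + \dots + D(w_n)
= \lim_{i \to \infty} \vol(\rho_i) .
\]
By Theorem \ref{thm:mainestimate}, this limit is zero or has absolute value at most
$\vol(M) - 2.1$. The assertion for cusped manifolds now follows from
Theorem \ref{thm:CM}.
\hfill $\square$

\blank

The figure-eight knot complement has the non-hyperbolic filling $S^3$, and its character
variety is an affine curve, which is not compact. Hence equality does occur in
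Theorems \ref{thm:main} and \ref{thm:ideal}.

\end{document}
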